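\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\KM}{K^{\mathrm M}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\title{Tropical ovals and stably irrational hypersurfaces over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

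\begin{abstract}
We prove that, in every degree $d\geq 4$ and every dimension $n\geq 2$, a positive proportion of the hypersurfaces over $\Q$ are stably irrational over $\C$. This proportion tends to one along suitable sequences of number fields. More generally, over any non-trivially valued field, the geometrically stably irrational hypersurfaces of degree $d\geq 4$ contain a non-empty open set for the valuation topology. The main tool is an obstruction to the decomposition of the diagonal that is read off from a bounded piece of the variety and survives small changes of its equations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Which smooth hypersurfaces in $\PP^{n+1}$ are stably rational? Since Voisin \cite{voisin} and Colliot-Th\'el\`ene and Pirutka \cite{CTP} introduced the specialization method, this question has mostly been studied for \emph{very general} hypersurfaces. Totaro \cite{totaro} and Schreieder \cite{schreieder} proved their stable irrationality under a linear and a logarithmic lower bound on the degree, respectively. Nicaise and Ottem \cite{NO} reached the quartic fivefold by means of tropical degenerations. The restriction on the dimension has recently been removed: by Hotchkiss \cite{hotchkiss} in degree at least five, by B\"ohning, Graf von Bothmer, Pirutka and Zhang \cite{BBPZ} in degree four, and by Liang and Xu \cite{LX} in characteristic two.

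A theorem about very general hypersurfaces discards countably many closed subsets of the parameter space, and these could contain every point with algebraic coordinates. Some examples over number fields are known: quartic threefolds over $\overline{\Q}$ \cite{CTP}, hypersurfaces over $\Q$ in Totaro's range \cite{totaro}, and hypersurfaces over $\Q$ whose ratio of degree to dimension is arbitrarily small \cite{schreieder}. The theorems that cover all dimensions, however, are stated over uncountable fields or for algebraically independent coefficients.

In this paper we replace ``very general'' by a congruence condition. Let $d\geq 4$ and $n\geq 2$. We prove the following.
\begin{itemize}
\item A positive proportion of the degree $d$ hypersurfaces in $\PP^{n+1}_{\Q}$ are smooth and not retract rational over $\C$; in particular, they are stably irrational. The same holds over every number field. We can moreover arrange that the torsion order is divisible by every integer $m\leq d/2$ (Theorem \ref{theo:density}).

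\item Over a number field of degree $r$ in which $2$ splits completely, the proportion of geometrically stably irrational hypersurfaces tends to $1$ exponentially fast in $r$ (Theorem \ref{theo:limit}).

\item Over any field with a non-trivial real valuation, there is a ball in the space of forms of degree $d$ in which \emph{every} smooth hypersurface is geometrically stably irrational. There is no condition on the characteristic or the residue characteristic. The result extends to complete intersections with an equation of degree at least four, in any smooth projective variety with a rational point (Theorem \ref{theo:main}).

\item The congruences can be made explicit. For instance, every smooth quartic threefold whose equation has integer coefficients and is congruent modulo $32$ to
$$x_1x_2x_3(x_3-x_0)+x_0^2x_4^2+2x_0(x_1+x_2)(x_0^2+x_1x_2)$$
is stably irrational over $\C$ (Example \ref{exam:32}).
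\end{itemize}
We obtain nothing about cubic hypersurfaces, which are the main open case of the rationality problem, and we do not prove that the proportion over $\Q$ is equal to one.

The obstruction that we use imitates a familiar argument over $\R$. If a real polynomial is close to a sum of squares minus one, then its zero locus has an oval, and the oval persists under perturbation whatever happens far away from it. Over an algebraically closed valued field there is no notion of positivity, but there is a substitute. Fix invertible functions $z_1,\ldots,z_s$, and only consider points, with values in valued field extensions, where the valuations of the $z_i$ are independent modulo $2$. At such a point, no cancellation can occur in a sum $\sum_j z^{a_j}w_j^2$ whose exponents $a_j$ have different parities. An equation of this shape can therefore separate a bounded set of these points from all the others. We call such a set an \emph{oval}. Counting the points of a zero-cycle in the oval, with suitable weights, gives a non-trivial invariant of rational equivalence (Theorem \ref{theo:obstruction}).

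This construction builds on earlier ideas. The use of a symbol $\{z_1,\ldots,z_s\}$ together with subforms of a Pfister form goes back to \cite{AM,CTO} and was developed in \cite{HPT,schreieder}; the analogue for $m$-th powers is due to Schreieder \cite{schreieder-torsion}, and a criterion of this type based on convex geometry appears in \cite{LX}. Detecting a class by means of a valuation that is non-trivial on the constants is an idea of Gabber \cite{gabber}. Our invariant is a local version of Merkurjev's pairing between zero-cycles and unramified classes \cite{merkurjev}, with values in the tropical quotient of Milnor $K$-theory studied in \cite{liu,mikami}. To reach degree four, we use products of quadrics that vanish on a toric subvariety and give different weights to the normal directions, as in \cite{BBPZ}. The new feature is that the invariant is defined on the smooth hypersurface itself and depends only on a bounded piece of it. No class has to be unramified globally, and no special fiber has to be analyzed. This is why the obstruction is an open condition, and why a single prime number can play the role of all the degeneration parameters.

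Section \ref{sec:obstruction} constructs the obstruction. In Section \ref{sec:trop} we produce ovals from configurations of lattice points, in the spirit of Viro's patchworking \cite{viro}. We apply this to hypersurfaces and complete intersections in Section \ref{sec:hyp}, and derive the arithmetic consequences in Section \ref{sec:arith}.

\medskip
\noindent{\bf Notations.}
Throughout, $K$ is a field with a non-trivial valuation $v\colon K^\times\to\R$, and $k$ is an algebraic closure of $K$ with a fixed extension of $v$. We choose $\pi\in K^\times$ of positive valuation and normalize $v$ by $v(\pi)=1$. The group $\Gamma=v(k^\times)$ is divisible and contains $\Q$.

A \emph{valued extension} of $k$ is a field extension $L$ with a valuation that extends $v$. We denote this valuation again by $v$, and we put $v(0)=\infty$. Its value group $\Gamma_L$ may have arbitrary rank. The quotient
$$\Lambda_L=\Gamma_L/\Gamma$$
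is torsion free, and we write $\bar v(x)$ for the class of $v(x)$ in $\Lambda_L$. Products of ordered groups are ordered lexicographically. Finally, $m$ denotes an integer with $m\geq2$.

\section{An obstruction from valuations}\label{sec:obstruction}

\subsection{Torsion orders}
For a proper $k$-scheme $X$ and a field extension $F$ of $k$, let $A_0(X_F)$ be the kernel of the degree map on $\CH_0(X_F)$. If $X$ is a smooth proper variety, its \emph{torsion order} $\Tor(X)$ is the least positive integer that kills $A_0(X_F)$ for every $F$. If there is no such integer we put $\Tor(X)=\infty$, which we regard as divisible by every integer. One has $\Tor(X)=1$ if and only if $X$ admits a decomposition of the diagonal. This is the case if $X$ is retract rational, and in particular if it is stably rational. We refer to \cite{CTP,CL} for these facts.

\subsection{Determinants of symbols}
We use the following standard properties of the norm maps $N$ and the residue maps $\partial$ in Milnor $K$-theory \cite[Chapter 7]{GS}. Residues are normalized by $\partial\{\tau,u_1,\ldots,u_r\}=\{\bar u_1,\ldots,\bar u_r\}$ for a uniformizer $\tau$ and units $u_i$.
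\begin{enumerate}[(K1)]
\item Let $L'/L$ be a finite extension of inseparable degree $[L':L]_i$. The image of $N_{L'/L}(\beta)$ in $\KM_*(\overline L)$ is $[L':L]_i\sum_\sigma\sigma(\beta)$, where $\sigma$ runs through the $L$-embeddings of $L'$ into $\overline L$.
\item Let $C$ be a regular proper integral curve over a field $F$. Then $\sum_{P\in C}N_{F(P)/F}\circ\partial_P=0$. If $C\to\PP^1_F$ is a finite morphism and $Q$ is a closed point of $\PP^1_F$, then
$$\partial_Q\circ N_{F(C)/F(t)}=\sum_{P\mapsto Q}N_{F(P)/F(Q)}\circ\partial_P.$$
\item If $F$ is algebraically closed, then $\KM_{r+1}(F(t))$ is generated by the symbols $\{c_0,\ldots,c_r\}$ and $\{t-a,c_1,\ldots,c_r\}$, with $a\in F$ and $c_i\in F^\times$.
\end{enumerate}

Let $L$ be a valued extension of $k$ such that $\Lambda_L$ is free of rank $r$. After choosing a generator of $\bigwedge^r\Lambda_L$, we get a homomorphism
$$D_L\colon \KM_r(L)\to \textstyle\bigwedge^r\Lambda_L=\Z,\qquad
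\{x_1,\ldots,x_r\}\mapsto \bar v(x_1)\wedge\cdots\wedge\bar v(x_r).$$
It respects the Steinberg relation because at least one of $v(x)$, $v(1-x)$ and $v(x)-v(1-x)$ is zero. The choice of generator only affects the sign. For any extension of $v$ to $\overline L$ we have $\Lambda_{\overline L}=\Lambda_L\otimes\Q$, so that the same formula extends $D_L$ to a homomorphism $\overline D_L\colon\KM_r(\overline L)\to\Q$.

\begin{lemm}\label{lemm:norm}
Let $L'$ be a finite extension of $L$, and let $v_1,\ldots,v_\ell$ be the extensions of $v$ to $L'$. Then each group $\Lambda_{(L',v_j)}$ is free of rank $r$, and there are integers $c_j$ such that
$$D_L\circ N_{L'/L}=\sum_{j=1}^\ell c_j\,D_{(L',v_j)}.$$
\end{lemm}
\begin{proof}
The torsion free group $\Lambda_{(L',v_j)}$ contains $\Lambda_L$ as a subgroup of finite index $e_j$, the ramification index of $v_j$. Thus it is free of rank $r$.

Fix an extension of $v$ to $\overline L$. If an embedding $\sigma\colon L'\to\overline L$ induces the valuation $v_j$, then $\overline D_L\circ\sigma=e_j^{-1}D_{(L',v_j)}$, for a suitable choice of sign that is independent of $\sigma$. The number of these embeddings, multiplied by $[L':L]_i$, is the degree $n_j$ of the henselization of $(L',v_j)$ over the henselization of $L$. By (K1), the formula holds with $c_j=n_j/e_j$. This is an integer, because $n_j$ is the product of $e_j$, the residue degree and the defect, and the defect is an integer by Ostrowski's lemma; see \cite{EP}.
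\end{proof}

Now let $F$ be a henselian valued extension of $k$ such that $\Lambda_F$ is free of rank $s$. The valuation extends uniquely to every algebraic extension of $F$, so that the \emph{open unit disc}
$$\mathbb D=\{Q\text{ a closed point of }\A^1_F\mid v(t(Q))>0\}$$
is well defined. We put a valuation $v^+$ on $F(t)$, with values in $\Gamma_F\times\Z$, by setting
$$v^+\Big(\sum_i c_it^i\Big)=\min_i\,(v(c_i),i).$$
The element $\varepsilon=v^+(t)=(0,1)$ is positive, and smaller than every positive element of $\Gamma_F$. We orient $\Lambda_{(F(t),v^+)}$ by $\varepsilon$ followed by an oriented basis of $\Lambda_F$. The next lemma is a residue theorem for $\mathbb D$.

\begin{lemm}\label{lemm:disc}
For every $\beta$ in $\KM_{s+1}(F(t))$, we have
$$\sum_{Q\in\mathbb D}D_F\big(N_{F(Q)/F}\,\partial_Q\beta\big)=D_{(F(t),v^+)}(\beta).$$
\end{lemm}
\begin{proof}
Let $\bar\beta$ be the image of $\beta$ in $\KM_{s+1}(\overline F(t))$. The points $a\in\overline F$ above a closed point $Q$ correspond to the $F$-embeddings $\sigma$ of $F(Q)$ into $\overline F$. Their ramification index is $[F(Q):F]_i$, so that $\partial_a\bar\beta=[F(Q):F]_i\,\sigma(\partial_Q\beta)$. By (K1), the left hand side equals $\sum_{v(a)>0}\overline D_F(\partial_a\bar\beta)$. The valuation $v^+$ extends to $\overline F(t)$ by the same formula. Thus both sides extend to homomorphisms $\KM_{s+1}(\overline F(t))\to\Q$, and it is enough to compare these on the generators in (K3).

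Both vanish on $\{c_0,\ldots,c_s\}$, because $\Lambda_{\overline F}$ has dimension $s$ over $\Q$. If $v(a)\leq 0$, then $v^+(t-a)=v(a)$, and both vanish on $\{t-a,c_1,\ldots,c_s\}$ for the same reason. If $v(a)>0$, then $v^+(t-a)=\varepsilon$, and both take the value $\overline D_F\{c_1,\ldots,c_s\}$ on this symbol.
\end{proof}

\subsection{Ovals}
Let $U$ be an affine $k$-scheme of finite type, and let $z=(z_1,\ldots,z_s)$ be a tuple of invertible functions on $U$, with $s\geq1$. A point $P\in U(L)$ with values in a valued extension $L$ of $k$ is called \emph{admissible} if
$$\bar v(z_1(P))\wedge\cdots\wedge\bar v(z_s(P))\notin m\textstyle\bigwedge^s\Lambda_L.$$
For $m$ prime, this says that the classes $\bar v(z_i(P))$ are linearly independent modulo $m$.

\begin{lemm}\label{lemm:nocancel}
Let $P\in U(L)$ be admissible, and let $a$ and $b$ be distinct elements of $\Z^s$.
\begin{enumerate}
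\item We have $v(z^a(P))\neq v(z^b(P))$.
\item If $a-b$ is primitive, then $v(z^a(P)x^m)\neq v(z^b(P)y^m)$ for all $x,y\in L^\times$.
\end{enumerate}
\end{lemm}
\begin{proof}
Write $a-b$ as a multiple of a primitive vector $c$. If either statement fails, then $\bar v(z^c(P))$ lies in $m\Lambda_L$; in the first case it is zero, since $\Lambda_L$ is torsion free. Complete $c$ to a basis of $\Z^s$. Replacing $z_1,\ldots,z_s$ by the corresponding monomials only changes the sign of the wedge product. Thus the wedge product is divisible by $m$, which is a contradiction.
\end{proof}

\begin{defi}\label{defi:oval}
An \emph{$m$-oval} on $U$ is a pair $(z,h)$, with $z$ as above and $h\in\mathcal O(U)$, that has the following properties.
\begin{enumerate}[(O1)]
\item There is a positive element $\delta$ of $\Gamma$ such that every admissible point $P$ with $v(h(P))\geq0$ satisfies $v(h(P))\geq\delta$.
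\item If $P$ is admissible and $v(h(P))\geq 0$, then for every $g\in\mathcal O(U)$ there is an element $\gamma$ of $\Gamma$ such that $v(g(P))\geq\gamma$.
\item There are a henselian valued extension $F$ of $k$ and a point $P_0\in U(F)$ such that $v(h(P_0))>0$ and the classes $\bar v(z_i(P_0))$ form a basis of $\Lambda_F$.
\end{enumerate}
\end{defi}

Thus the set of admissible points with $v(h)\geq0$ is separated from the other admissible points, is bounded in $U$, and is not empty.

\begin{theo}\label{theo:obstruction}
Let $X$ be a proper $k$-scheme with an affine open subscheme $U$ that carries an $m$-oval, and let $F$ be as in {\rm (O3)}. Then there is a surjective homomorphism $A_0(X_F)\to\Z/m\Z$. In particular, if $X$ is a smooth variety, then $m$ divides $\Tor(X)$, and $X$ is not retract rational.
\end{theo}
\begin{proof}
Let $\Omega$ be the set of closed points $P$ of $U_F$ such that $v(h(P))>0$. For a closed point $P$ of $X_F$, we put
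$$\Phi(P)=\begin{cases}
D_F\big(N_{F(P)/F}\{z_1(P),\ldots,z_s(P)\}\big)&\text{if }P\in\Omega,\\
0&\text{otherwise,}\end{cases}$$
and we extend $\Phi$ linearly to zero-cycles. We have $\Phi(P_0)=\pm1$, whereas $\Phi$ vanishes on every point of $X(k)$. Thus it suffices to prove that $\Phi$ is divisible by $m$ on cycles that are rationally equivalent to zero.

Let $\iota\colon C\to X_F$ be the normalization of an integral closed curve in $X_F$, let $E$ be its function field, and let $g\in E^\times$. We must show that $m$ divides $\Phi(\iota_*\dv g)$. This is clear if $\iota(C)$ does not meet $U_F$. Otherwise, the generic point of $C$ defines a point $\eta\in U(E)$, and we view $h$ and the $z_i$ as elements of $E$. We set
$$\beta=\{g,z_1,\ldots,z_s\}\in\KM_{s+1}(E),\qquad
r_P=D_F\big(N_{F(P)/F}\,\partial_P\beta\big)$$
for every closed point $P$ of $C$. Let $C^+$ be the set of closed points $P$ such that $h$ is regular at $P$ and $v(h(P))>0$. We will compute $\sum_{P\in C^+}r_P$ modulo $m$ in two ways. Both use the following consequence of the definition of admissibility:
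\begin{itemize}
\item[$(*)$] Let $v'$ be an extension of the valuation of $F$ to $E$ such that $\Lambda_{(E,v')}$ is free of rank $s+1$. If $\eta$ is not admissible with respect to $v'$, then $m$ divides $D_{(E,v')}(\beta)$.
\end{itemize}

\emph{Step 1: the sum is congruent to $\Phi(\iota_*\dv g)$.}
If $\iota(P)$ lies in $U_F$, then the $z_i$ are units at $P$, so that $\partial_P\beta=\ord_P(g)\{z_1(P),\ldots,z_s(P)\}$. Therefore the points of $C^+$ above $U_F$ contribute exactly $\Phi(\iota_*\dv g)$.

Now let $P$ be a point of $C^+$ such that $\iota(P)\notin U_F$. Choose a uniformizer $\tau$ at $P$, and consider the composite valuation
$$v_P\colon E^\times\to\Z\times\Gamma_{F(P)},\qquad
x\mapsto\big(\ord_P(x),\,v\big((x\tau^{-\ord_P(x)})(P)\big)\big).$$
We have $D_{(E,v_P)}=\pm D_{F(P)}\circ\partial_P$, as one checks on the symbols $\{\tau,u_1,\ldots,u_s\}$ and $\{u_0,\ldots,u_s\}$ with $u_i$ units at $P$. By Lemma \ref{lemm:norm}, it follows that $r_P$ is a multiple of $D_{(E,v_P)}(\beta)$.

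Since $U$ is affine and $X$ is separated, some element of $\mathcal O(U)$ has a pole at $P$. Its value under $v_P$ is smaller than every element of $\Gamma$. On the other hand, $v_P(h)>0$ because $P\in C^+$. By (O2), the point $\eta$ is not admissible with respect to $v_P$, so that $m$ divides $r_P$ by $(*)$.

\emph{Step 2: the sum is divisible by $m$.}
If $h$ is algebraic over $F$, then $C^+$ is either empty or the set of all closed points of $C$, and the sum vanishes by (K2). Otherwise, $t=h$ defines a finite morphism $C\to\PP^1_F$, and $C^+$ is the preimage of $\mathbb D$. By (K2) and Lemma \ref{lemm:disc},
$$\sum_{P\in C^+}r_P=D_{(F(t),v^+)}\big(N_{E/F(t)}\beta\big).$$
By Lemma \ref{lemm:norm}, the right hand side is an integral linear combination of the numbers $D_{(E,v')}(\beta)$, where $v'$ runs through the extensions of $v^+$ to $E$. Each of these extensions satisfies $0<v'(h)=\varepsilon<\delta$. By (O1), the point $\eta$ is not admissible with respect to $v'$, and we conclude by $(*)$.
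\end{proof}

\section{Tropical construction of ovals}\label{sec:trop}

\subsection{The model equation}
\begin{defi}\label{defi:config}
An \emph{oval configuration} in $\Z^s$ consists of points $a_0,\ldots,a_\rho$ and a finite set $B$ such that:
\begin{enumerate}[(i)]
\item the vectors $a_i-a_j$ for $i\neq j$, and the vectors $a_i-b$ for $b\in B$, are primitive;
\item $a_0$ lies in the interior of the convex hull of $B$ in $\R^s$.
\end{enumerate}
\end{defi}

We fix an oval configuration and an integer $\ell\geq0$, and we consider the ring
$$A=k[z_1^{\pm1},\ldots,z_s^{\pm1},w_0,\ldots,w_\rho,y_1,\ldots,y_\ell].$$
The \emph{model polynomial} of the configuration is
$$\varphi=z^{a_0}(w_0^m-w_0)+\sum_{j=1}^{\rho}z^{a_j}w_j^m+\pi\sum_{b\in B}z^b.$$
The variables $y_i$ will only be needed for subvarieties of higher codimension. If $S$ is a finite set of monomials in $A$ and $M$ is a real number, we say that an element of $A$ is \emph{$(S,M)$-small} if it is a linear combination of monomials in $S$ with coefficients of valuation at least $M$.

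\begin{prop}\label{prop:model}
For every finite set $S$ of monomials there is a number $M\geq1$ with the following property. If $\epsilon_0,\ldots,\epsilon_\ell$ are $(S,M)$-small, then the scheme
$$U=\Spec A/(\varphi+\epsilon_0,\ y_1+\epsilon_1,\ \ldots,\ y_\ell+\epsilon_\ell)$$
carries an $m$-oval. Moreover, the point $P_0$ in {\rm (O3)} can be chosen such that every monomial in $A$ has valuation greater than $-1$ at $P_0$.
\end{prop}
\begin{proof}
By (ii), every standard basis vector of $\Z^s$, as well as its negative, is a non-negative rational combination of the vectors $b-a_0$. Thus there is a positive integer $C$ such that, at every point with values in a valued extension and for every positive integer $\lambda$,
\begin{equation}\label{eq:walls}
v(z^{b-a_0})\geq-\lambda\text{ for all }b\in B
\quad\Longrightarrow\quad |v(z_i)|\leq C\lambda\text{ for all }i.
\end{equation}
We define
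$$H_0=\sum_{j=0}^\rho z^{a_j-a_0}w_j^m+\pi\sum_{b\in B}z^{b-a_0},\qquad
H_i=H_{i-1}^m+z_1y_i^m\quad(1\leq i\leq\ell),$$
so that $z^{-a_0}\varphi=H_0-w_0$. We put $R=m^\ell C+1$ and $h=\pi^RH_\ell$, and we will show that $(z,h)$ is an $m$-oval if $M$ is large enough.

At an admissible point, the non-zero terms of $H_0$ have pairwise distinct valuations. This follows from (i) and Lemma \ref{lemm:nocancel}, because $\pi$ is an $m$-th power in $k$. Hence $v(H_0)$ is the minimum of the valuations of these terms. For the same reason,
$$v(H_i)=\min\{m\,v(H_{i-1}),\,v(z_1y_i^m)\}\qquad(1\leq i\leq \ell).$$

Consider an admissible point of $U$ where $v(h)\geq0$. By descending induction on $i$, all the functions $H_i$ and $z_1y_i^m$ have valuation at least $-R$ at this point, and so do all the terms of $H_0$. By \eqref{eq:walls}, we get $|v(z_i)|\leq C(R+1)$ for all $i$. It follows that the $v(w_j)$ and $v(y_i)$ are bounded below by a rational constant that depends neither on the point nor on the $\epsilon_i$. This proves (O2).

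These bounds also allow us to choose $M\geq 1$ in such a way that $z^{-a_0}\epsilon_0$ and $\epsilon_1,\ldots,\epsilon_\ell$ have positive valuation at every such point. The equations of $U$ then give
$$v(H_0-w_0)>0,\qquad v(y_i)>0\quad(1\leq i\leq\ell).$$
If $v(H_0)$ were negative, we would have $v(w_0)=v(H_0)$ and therefore $v(w_0^m)<v(H_0)$. This is impossible, because $w_0^m$ is a term of $H_0$. Thus $v(H_0)\geq0$. In particular, $v(\pi z^{b-a_0})\geq0$ for all $b\in B$, so that $|v(z_1)|\leq C$ by \eqref{eq:walls}. By induction on $i$, we obtain $v(H_i)\geq-m^iC$. Hence $v(h)\geq1$, which proves (O1).

To prove (O3), we equip $k(z_1,\ldots,z_s)$ with the valuation
$$\sum_a c_az^a\mapsto\min_a\,(v(c_a),a)\in\Gamma\times\Z^s,$$
and we let $F$ be its henselization. The classes $\bar v(z_i)$ form a basis of $\Lambda_F$. We set $w_1=\cdots=w_\rho=0$. Then $z^{-a_0}(\varphi+\epsilon_0)$ and the $y_i+\epsilon_i$ become polynomials in $w_0,y_1,\ldots,y_\ell$ over the valuation ring of $F$, with reductions $w_0^m-w_0$ and $y_i$. The origin is a simple zero of the reduced system. By Hensel's lemma, it lifts to a point $P_0\in U(F)$ at which $w_0$ and the $y_i$ have positive valuation. At this point $v(h)>0$. The last assertion holds because $|v(z^a)|$ is smaller than every positive element of $\Gamma$, for all $a\in\Z^s$.
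\end{proof}

\subsection{Approximating the model}
The model polynomial can have a large degree in the coordinates of interest. By Proposition \ref{prop:model}, it is enough to approximate it, and for this we only need to realize its terms modulo the preceding ones.

\begin{defi}\label{defi:triangular}
A \emph{triangular system} for an oval configuration is a family of elements $g_0,\ldots,g_\rho$ and $g_b$, $b\in B$, of $K[z_1^{\pm1},\ldots,z_s^{\pm1},w_0,\ldots,w_\rho]$ such that
\begin{align*}
g_j&\equiv z^{a_j}w_j^m &&\bmod (w_1,\ldots,w_{j-1})\qquad(1\leq j\leq\rho),\\
g_0&\equiv z^{a_0}(w_0^m-w_0) &&\bmod (w_1,\ldots,w_\rho),\\
g_b&\equiv z^b &&\bmod (w_1,\ldots,w_\rho)\qquad(b\in B).
\end{align*}
\end{defi}

\begin{lemm}\label{lemm:rescale}
For every triangular system there is a finite set $S_0$ of monomials with the following property. For every $M$, there are a $K$-linear combination $f$ of the members of the system and positive integers $e_1,\ldots,e_\rho$ such that the substitution $w_j\mapsto\pi^{e_j}w_j$, $1\leq j\leq\rho$, transforms $f$ into the sum of $\varphi$ and an $(S_0,M)$-small element.
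\end{lemm}
\begin{proof}
Let $S_0$ be the set of monomials that occur in the differences of the two sides of the congruences in Definition \ref{defi:triangular}. For a positive integer $e$, we put $e_j=(m+1)^{\rho-j}e$ and
$$f=g_0+\sum_{j=1}^\rho\pi^{-me_j}g_j+\pi\sum_{b\in B}g_b.$$
After the substitution, the right hand sides of the congruences contribute exactly $\varphi$. Every remaining term of $g_j$, for $j\geq1$, is divisible by some $w_i$ with $1\leq i<j$. The valuation of its coefficient therefore increases by at least $e_i-me_j\geq e$. Every remaining term of $g_0$ or $g_b$ is divisible by some $w_i$ with $i\geq1$, and the valuation of its coefficient increases by at least $e$, as well. Thus it suffices to take $e$ large.
\end{proof}

\section{Hypersurfaces and complete intersections}\label{sec:hyp}

\subsection{Triangular systems of degree $2m$}
If $s$ is large compared to $m$, the polynomials of degree at most $2m$ in $z_1,\ldots,z_s$ have a Newton polytope without interior lattice points. To satisfy condition (ii) of Definition \ref{defi:config}, we introduce further variables and force them to be close to the inverses of the $z_i$. Each inverse is used to construct the next one.

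\begin{prop}\label{prop:system}
Let $N\geq3$. There are an oval configuration and an open subscheme $W$ of $\A^N_K$ with
$$\mathcal O(W)=K[z_1^{\pm1},\ldots,z_s^{\pm1},w_0,\ldots,w_\rho]$$
such that the polynomials of degree at most $2m$ on $\A^N_K$ contain a triangular system for this configuration.
\end{prop}
\begin{proof}
In all cases, $z_1,\ldots,z_s$ and $w_0=u$ will be among the coordinates on $\A^N_K$, and $W$ will be the locus where $z_1\cdots z_s\neq0$. Writing $\mathbf e_1,\ldots,\mathbf e_s$ for the standard basis of $\Z^s$, we take
$$a_0=\mathbf e_{s-1}+\mathbf e_s,\qquad
B=\{a_0\pm\mathbf e_i\mid 1\leq i\leq s\},\qquad
g_0=z_{s-1}z_s(u^m-u).$$
Condition (ii) of Definition \ref{defi:config} holds, and $g_0$ has degree $m+2\leq2m$.

If $N$ is $3$ or $4$, we take $s=2$ and $g_b=z^b$ for all $b\in B$. For $N=4$, we let $w_1$ be the fourth coordinate, and we put $a_1=0$ and $g_1=w_1^m$. Condition (i) is immediate.

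If $N\geq5$, we write $N=3s-4+\kappa$ with $s\geq3$ and $\kappa\in\{0,1,2\}$. We denote the coordinates on $\A^N_K$ by
$$z_1,\ldots,z_s,\qquad u,\qquad q_1,\ldots,q_{s-2},\qquad p_2,\ldots,p_{s-2},\qquad t_1,\ldots,t_\kappa,$$
and we set
$$Q_j=z_jq_j-1,\qquad P_j=p_j-z_{j-1}z_j.$$
Let $w_1,\ldots,w_\rho$ be the functions
$$Q_1,\ P_2,\ Q_2,\ \ldots,\ P_{s-2},\ Q_{s-2},\ t_1,\ldots,t_\kappa,$$
in this order. Since $q_j=(Q_j+1)/z_j$ and $p_j=P_j+z_{j-1}z_j$, the ring $\mathcal O(W)$ has the required form. To each of these functions $w$ we attach an exponent $a$ and a polynomial $g$ as follows, where $2\leq j\leq s-2$ and the last two rows only occur if the corresponding variable does:
$$\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|c}
w&a&g\\ \hline
Q_1&0&Q_1^m\\
P_j&\mathbf e_s-\mathbf e_{j-1}&z_s\big(q_{j-1}p_j^m+(P_j^m-p_j^m)/z_{j-1}\big)\\
Q_j&\mathbf e_{j-1}&(p_jq_j-z_{j-1})\,Q_j^{m-1}\\
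t_1&\mathbf e_{s-2}&z_{s-2}\,t_1^m\\
t_2&\mathbf e_1+\mathbf e_{s-1}&z_1z_{s-1}\,t_2^m
\end{array}$$
As $P_j^m-p_j^m$ is divisible by $z_{j-1}$, every entry in the last column is a polynomial of degree at most $2m$. In the second row we have $g\equiv z^aw^m$ modulo $Q_{j-1}$, because $q_{j-1}\equiv z_{j-1}^{-1}$. In the third row the same congruence holds modulo $P_j$, because $p_jq_j-z_{j-1}\equiv z_{j-1}Q_j$. In the other rows, $g=z^aw^m$.

For $b=a_0-\mathbf e_i$ with $i\leq s-2$, we put $g_b=z_{s-1}z_sq_i$, which is congruent to $z^b$ modulo $Q_i$. For the other elements $b$ of $B$, we put $g_b=z^b$. These are polynomials of degree at most $3$.

It remains to check condition (i). The sets of indices at which the points $a_0,\ldots,a_\rho$ have odd coordinates are taken, without repetition, from the list
$$\{s-1,s\},\qquad\emptyset,\qquad\{i,s\}\text{ and }\{i\}\ \ (1\leq i\leq s-3),\qquad\{s-2\},\qquad\{1,s-1\}.$$
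For the points of $B$, these sets are
$$\{s-1\},\qquad\{s\},\qquad\{i,s-1,s\}\ \ (1\leq i\leq s-2).$$
All the sets in these two lists are distinct. Thus each of the vectors in condition (i) has an odd coordinate. Since all coordinates of these vectors lie between $-2$ and $2$, that coordinate is $\pm1$, and the vector is primitive.
\end{proof}

\subsection{Open sets of stably irrational varieties}
For a polynomial $G$ over $k$, we denote by $v(G)$ the minimum of the valuations of its coefficients.

\begin{theo}\label{theo:main}
Let $n\geq2$ and $c\geq1$. Let $Y\subset\PP^r_K$ be a smooth, geometrically connected, projective variety of dimension $n+c$ with a $K$-rational point. Let $d_1,\ldots,d_c$ be positive integers such that $d_1\geq2m$.

Then there are forms $F_1,\ldots,F_c$ over $K$ of degrees $d_1,\ldots,d_c$ and a number $M$ with the following property. Let $F'_1,\ldots,F'_c$ be any forms over $k$ of the same degrees such that $v(F'_i-F_i)\geq M$ for all $i$. If
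$$X=Y_k\cap\{F'_1=\cdots=F'_c=0\}$$
is smooth of dimension $n$, then $m$ divides $\Tor(X)$. In particular, $X$ is not retract rational.
\end{theo}
\begin{proof}
Set $N=n+1$ and $\ell=r-N$. We choose an affine chart of $\PP^r_K$ with coordinates $x_1,\ldots,x_N,y_1,\ldots,y_\ell$ such that $Y$ passes through the origin with tangent space $y_c=\cdots=y_\ell=0$. Since $Y$ is smooth, there are polynomials
$$G_i=y_i+(\text{terms of degree}\geq2)\qquad(c\leq i\leq\ell)$$
that vanish on $Y$, and a polynomial $G$ with constant term $1$, such that the $G_i$ define $Y$ on the locus where $G\neq0$. (For $Y=\PP^r_K$ there are no $G_i$, and we take $G=1$.) If we substitute $(\pi^ex,\pi^ey)$ for $(x,y)$ and divide the $G_i$ by $\pi^e$, then $v(G_i-y_i)$ and $v(G-1)$ tend to infinity with $e$. We will choose this dilation of the coordinates in a moment.

We apply Proposition \ref{prop:system} to the affine space with coordinates $x_1,\ldots,x_N$. In this way, every polynomial in $x$ and $y$ becomes an element of the ring $A=\mathcal O(W_k\times\A^\ell_k)$ of Section \ref{sec:trop}. Let $S$ be a finite set of monomials in $A$ that contains the set $S_0$ of Lemma \ref{lemm:rescale}, and whose span contains all polynomials in $x$ and $y$ of degree at most the maximum of the $d_i$, the $\deg G_i$ and $\deg G$. Rescaling the variables $w_j$ does not affect this property. Let $M_0$ be the number that Proposition \ref{prop:model} attaches to $S$.

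We now make three choices, in the following order.
\begin{enumerate}
\item By Lemma \ref{lemm:rescale}, after rescaling $w_1,\ldots,w_\rho$ we can find a polynomial $f\in K[x]$ of degree at most $2m$ such that $f-\varphi$ is $(S,M_0)$-small.
\item We choose the dilation above in such a way that $G-1$ and the $G_i-y_i$ are $(S,M_0)$-small. In the resulting coordinates, we let $F_1,\ldots,F_c$ be the homogenizations of $f,y_1,\ldots,y_{c-1}$ in degrees $d_1,\ldots,d_c$.
\item We choose $M$ so large that every polynomial $g$ in $x$ and $y$ of degree at most $\max_i d_i$ with $v(g)\geq M$ is $(S,M_0)$-small.
\end{enumerate}

Let $F'_1,\ldots,F'_c$ be as in the statement. Let $U'$ be the closed subscheme of $\Spec A$ defined by their dehomogenizations and by $G_c,\ldots,G_\ell$. By Proposition \ref{prop:model}, it carries an $m$-oval.

The affine open subscheme $U=X\cap\Spec A$ of $X$ is closed in $U'$, so that it inherits (O1) and (O2). Since $M_0\geq1$, the last assertion of Proposition \ref{prop:model} shows that $v(G(P_0)-1)>0$. Thus $G(P_0)\neq0$, so that $P_0$ lies on $Y$, and hence on $U$. Therefore $U$ carries an $m$-oval. As a complete intersection of positive dimension in $Y_k$, the smooth scheme $X$ is connected, and the result follows from Theorem \ref{theo:obstruction}.
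\end{proof}

\begin{coro}\label{coro:fields}
Let $d\geq4$ and $n\geq2$. Over every field that is not algebraic over a finite field, the smooth, geometrically stably irrational hypersurfaces of degree $d$ and dimension $n$ are Zariski dense in the space of all hypersurfaces of degree $d$ and dimension $n$.
\end{coro}
\begin{proof}
Such a field has a non-trivial real valuation, and a ball for this valuation is Zariski dense. Apply Theorem \ref{theo:main} with $Y=\PP^{n+1}_K$, $c=1$ and $m=2$.
\end{proof}

\begin{exam}\label{exam:32}
Let $K=\Q$ with the $p$-adic valuation, and take $\pi=p$, $m=2$ and $N=4$. In this case the model polynomial
$$\varphi=z_1z_2(w_0^2-w_0)+w_1^2+p\,(z_1+z_2)(1+z_1z_2)$$
is itself a quartic. We claim that every smooth quartic threefold with an equation $\varphi+p^5g$, where $g$ has integer coefficients and degree at most $4$, is stably irrational over $\C$.

We follow the proof of Proposition \ref{prop:model} with $\ell=0$ and $h=\lambda H_0$, where $\lambda\in k$ has valuation $\delta=1/10$. At an admissible point with $v(h)\geq0$, we have
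$$|v(z_i)|\leq1+\delta,\qquad 2v(w_0)\geq-\delta,\qquad 2v(w_1)\geq v(z_1z_2)-\delta.$$
Let $\mu=z_1^iz_2^jw_0^{e_0}w_1^{e_1}$ be a monomial of degree at most $4$. Then
$$v\big(\mu/(z_1z_2)\big)\geq-(1+\delta)\Big(\big|i+\tfrac{e_1}{2}-1\big|+\big|j+\tfrac{e_1}{2}-1\big|\Big)-2\delta\geq-4-6\delta>-5.$$
Thus $p^5g/(z_1z_2)$ has positive valuation at this point, and the argument given there shows that $v(H_0)\geq0$. This proves (O1), and the proofs of (O2) and (O3) are unchanged. For $p=2$ we obtain the example in the introduction.
\end{exam}

\section{Hypersurfaces over number fields}\label{sec:arith}

Let $E$ be a number field with ring of integers $\mathcal O_E$. The forms of degree $d$ in $n+2$ variables over $\mathcal O_E$ form a lattice $\mathcal V_E\cong\mathcal O_E^{\,\nu}$, where $\nu=\binom{n+1+d}{d}$. We fix a norm on $\mathcal V_E\otimes\R$. The \emph{proportion} of a subset $\Sigma$ of $\mathcal V_E$ is
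$$\liminf_{T\to\infty}\ \frac{\#\{F\in\Sigma\mid\|F\|\leq T\}}{\#\{F\in\mathcal V_E\mid\|F\|\leq T\}}.$$
A union of $j$ congruence classes modulo a non-zero ideal $\mathfrak a$ has proportion $j\,|\mathcal O_E/\mathfrak a|^{-\nu}$. Removing the forms that define singular hypersurfaces does not change proportions, since these forms lie in a proper Zariski closed subset.

Recall also that retract rationality is insensitive to extensions of algebraically closed base fields. Thus a variety over $E$ that is not retract rational over $\overline E$ is not retract rational over $\C$, for any embedding of $E$.

\begin{theo}\label{theo:density}
Let $d\geq4$ and $n\geq2$, and let $E$ be a number field. A positive proportion of the forms in $\mathcal V_E$ define a smooth hypersurface $X\subset\PP^{n+1}_E$ such that $\Tor(X_{\overline E})$ is divisible by every integer $m$ with $2\leq m\leq d/2$. In particular, these hypersurfaces are neither stably rational nor retract rational over $\C$.
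\end{theo}
\begin{proof}
Choose distinct maximal ideals $\mathfrak p_m$ of $\mathcal O_E$, one for each $m$ with $2\leq m\leq d/2$. We apply Theorem \ref{theo:main} to $K=E$ with the $\mathfrak p_m$-adic valuation, $Y=\PP^{n+1}_E$ and $c=1$. This produces a form $F_m$ and a number $M_m$. After scaling $F_m$ and adjusting $M_m$, we may assume that $F_m$ lies in $\mathcal V_E$, that $M_m$ is a positive integer, and that $m$ divides the geometric torsion order of every smooth hypersurface whose equation is congruent to $F_m$ modulo $\mathfrak p_m^{M_m}$. By the Chinese remainder theorem, these congruences together define a single congruence class in $\mathcal V_E$, and this class has positive proportion.
\end{proof}

A single prime is enough to obstruct stable rationality. When there are many small primes, it is therefore likely that one of them does so.

\begin{theo}\label{theo:limit}
Let $d\geq4$ and $n\geq2$. There is a real number $\theta<1$, depending only on $d$ and $n$, with the following property. Let $E$ be a number field with at least $r$ primes above $2$ of ramification index and residue degree one. Then the forms in $\mathcal V_E$ that define a smooth hypersurface that is not retract rational over $\overline E$ have proportion at least $1-\theta^r$.
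\end{theo}
\begin{proof}
We apply Theorem \ref{theo:main} to $K=\Q$ with the $2$-adic valuation, taking $\pi=2$, $m=2$, $Y=\PP^{n+1}_\Q$ and $c=1$. We may assume that the resulting form $F$ has integer coefficients and that $M$ is a positive integer.

Let $\mathfrak p_1,\ldots,\mathfrak p_r$ be primes of $E$ as in the statement. The $\mathfrak p_i$-adic valuation on $E$ is induced by an embedding of $E$ into $k=\overline\Q$. Hence a smooth hypersurface over $E$ is not retract rational over $\overline E$ as soon as its equation is congruent to $F$ modulo $\mathfrak p_i^M$ for at least one $i$.

Each ring $\mathcal O_E/\mathfrak p_i^M$ has $2^M$ elements. By the Chinese remainder theorem, the forms that satisfy at least one of these $r$ congruences have proportion $1-(1-2^{-M\nu})^r$. Thus we can take $\theta=1-2^{-M\nu}$.
\end{proof}

For example, let $p_1,p_2,\ldots$ be distinct primes congruent to $1$ modulo $8$. Then $2$ splits completely in $E_j=\Q(\sqrt{p_1},\ldots,\sqrt{p_j})$. The proportion of geometrically stably irrational hypersurfaces of degree $d$ and dimension $n$ over $E_j$ is thus at least $1-\theta^{2^j}$, which tends to $1$.

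\begin{rema}
The proofs of Theorems \ref{theo:density} and \ref{theo:limit} apply without change to complete intersections of dimension at least two in projective space, with $d$ the largest of the degrees. The proof of Theorem \ref{theo:density} also applies to forms over $\mathbb F_q[t]$, ordered by their degree in $t$, for every prime power $q$.
\end{rema}

\begin{thebibliography}{BBPZ26}

\bibitem[AM72]{AM} M.~Artin and D.~Mumford, \emph{Some elementary examples of unirational varieties which are not rational}, Proc. London Math. Soc. (3) \textbf{25} (1972), 75--95.

\bibitem[BBPZ26]{BBPZ} C.~B\"ohning, H.-C.~Graf von Bothmer, A.~Pirutka and Z.~Zhang, \emph{Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.

\bibitem[CL17]{CL} A.~Chatzistamatiou and M.~Levine, \emph{Torsion orders of complete intersections}, Algebra Number Theory \textbf{11} (2017), 1779--1835.

\bibitem[CT02]{gabber} J.-L.~Colliot-Th\'el\`ene, \emph{Exposant et indice d'alg\`ebres simples centrales non ramifi\'ees}, with an appendix by O.~Gabber, Enseign. Math. (2) \textbf{48} (2002), 127--146.

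\bibitem[CTO89]{CTO} J.-L.~Colliot-Th\'el\`ene and M.~Ojanguren, \emph{Vari\'et\'es unirationnelles non rationnelles: au-del\`a de l'exemple d'Artin et Mumford}, Invent. Math. \textbf{97} (1989), 141--158.

\bibitem[CTP16]{CTP} J.-L.~Colliot-Th\'el\`ene and A.~Pirutka, \emph{Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{49} (2016), 371--397.

\bibitem[EP05]{EP} A.~J.~Engler and A.~Prestel, \emph{Valued fields}, Springer, 2005.

\bibitem[GS06]{GS} P.~Gille and T.~Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge University Press, 2006.

\bibitem[HPT18]{HPT} B.~Hassett, A.~Pirutka and Yu.~Tschinkel, \emph{Stable rationality of quadric surface bundles over surfaces}, Acta Math. \textbf{220} (2018), 341--365.

\bibitem[Ho26]{hotchkiss} J.~Hotchkiss, \emph{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.

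\bibitem[LX26]{LX} J.~Liang and S.~Xu, \emph{Decompositions of the diagonal of complete intersections in products of projective spaces}, arXiv:2611.18966.

\bibitem[Li17]{liu} Y.~Liu, \emph{Weight decomposition of de Rham cohomology sheaves and tropical cycle classes for non-Archimedean spaces}, arXiv:1702.00047.

\bibitem[Me08]{merkurjev} A.~Merkurjev, \emph{Unramified elements in cycle modules}, J. London Math. Soc. (2) \textbf{78} (2008), 51--64.

\bibitem[Mi20]{mikami} R.~Mikami, \emph{Tropical analogs of Milnor $K$-groups and tropicalizations of Zariski--Riemann spaces}, arXiv:2009.04677.

\bibitem[NO22]{NO} J.~Nicaise and J.~C.~Ottem, \emph{Tropical degenerations and stable rationality}, Duke Math. J. \textbf{171} (2022), 3023--3075.

\bibitem[Sc19]{schreieder} S.~Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. \textbf{32} (2019), 1171--1199.

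\bibitem[Sc21]{schreieder-torsion} S.~Schreieder, \emph{Torsion orders of Fano hypersurfaces}, Algebra Number Theory \textbf{15} (2021), 241--270.

\bibitem[To16]{totaro} B.~Totaro, \emph{Hypersurfaces that are not stably rational}, J. Amer. Math. Soc. \textbf{29} (2016), 883--891.

\bibitem[Vi06]{viro} O.~Viro, \emph{Patchworking real algebraic varieties}, arXiv:math/0611382.

\bibitem[Vo15]{voisin} C.~Voisin, \emph{Unirational threefolds with no universal codimension 2 cycle}, Invent. Math. \textbf{201} (2015), 207--237.

\end{thebibliography}
\end{document}
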